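# Prescribing cuff lengths on a fixed hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every closed hyperbolic surface has, for all large $L$, a pants decomposition of any given topological type whose cuffs all have length $L+o(1)$. In genus at least four we prescribe the cuff lengths independently, to the same accuracy, subject to one necessary condition on their ratios. When that condition fails, the associated twist tori accumulate only on a closed subset of moduli space of codimension at least one.

## 1. Introduction

Fix a closed oriented surface $S$ of genus $g\ge2$, put $r=3g-3$, and let $\gamma=(\gamma_1,\dots,\gamma_r)$ be a pants decomposition. For a point $X$ of Teichmüller space $\mathcal T_g$, consider the set of **length vectors**
$$\mathcal L_\gamma(X)=\{(\ell_X(\phi\gamma_1),\dots,\ell_X(\phi\gamma_r)):\phi\in\mathrm{Mod}_g\}\subset\mathbb R^r_{>0}.$$
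It depends only on the image of $X$ in the moduli space $\mathcal M_g$. The **twist torus** $\mathbb T_\gamma(\boldsymbol\ell)$ consists of those $X\in\mathcal M_g$ with $\boldsymbol\ell\in\mathcal L_\gamma(X)$.

Mirzakhani conjectured that $\mathbb T_\gamma(L,\dots,L)$ equidistributes as $L\to\infty$ [Wr, Problem 13.2]. Calderon and Farre proved this for $\log L$ outside a set of density zero [CF]. Solan has announced a proof of the conjecture of Forni that removes the exceptional set [So].

Equidistribution produces surfaces *near* a given $X$ with the desired cuff lengths. But moving $X$ a distance $\delta$ can change a length of size $L$ by about $\delta L$. On $X$ itself one therefore obtains only cuffs of length $L+o(L)$. We reduce the error to $o(1)$, on every surface and for every large $L$.

**Theorem 1.1.** *Let $g\ge2$, let $X\in\mathcal M_g$, and let $\gamma$ be a pants decomposition. For every $\varepsilon>0$ and all sufficiently large $L$, the surface $X$ has a pants decomposition of type $\gamma$ with all cuff lengths in $(L-\varepsilon,L+\varepsilon)$.*

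These are the *good pants* from which Kahn and Markovic assemble finite covers in their proof of the Ehrenpreis conjecture [KM]. Theorem 1.1 shows that no cover is needed if one imposes no condition on the twists.

For unequal lengths there is an obstruction. As in [CF], for $\mathbf u\in\mathbb R^r_{>0}$ let $\nabla_\gamma(\mathbf u)$ count the pants of $S\setminus\gamma$ in which $\mathbf u$ makes one boundary length equal to the sum of the other two. Our main theorem says that such pants are the only obstruction.

**Theorem 1.2.** *Let $g\ge4$, let $X\in\mathcal M_g$, let $\gamma$ be a pants decomposition, and let $\mathbf u\in\mathbb R^r_{>0}$. The following are equivalent.*

1. *$\nabla_\gamma(\mathbf u)=0$.*
2. *Whenever $L_k\to\infty$ and $\boldsymbol\ell_k/L_k\to\mathbf u$, we have $\operatorname{dist}(\boldsymbol\ell_k,\mathcal L_\gamma(X))\to0$.*

When $\nabla_\gamma(\mathbf u)>0$, Calderon and Farre found limiting measures that are singular on the bundle of measured laminations over $\mathcal M_g$. This leaves open whether they are singular on $\mathcal M_g$, where the conjecture is posed. The obstruction behind Theorem 1.2 settles this.

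**Theorem 1.3.** *For $g\ge2$ there is a closed set $\mathcal R_g\subset\mathcal M_g$ of Hausdorff dimension at most $6g-7$ with the following property. If $\nabla_\gamma(\mathbf u)>0$ and $K\subset\mathcal M_g\setminus\mathcal R_g$ is compact, then*
$$\liminf_{L\to\infty}\ \inf_{X\in K}\operatorname{dist}(L\mathbf u,\mathcal L_\gamma(X))>0.$$
*In particular, every limit as $L\to\infty$ of probability measures on the tori $\mathbb T_\gamma(L\mathbf u)$ is supported on $\mathcal R_g$, and is singular to the Weil–Petersson volume.*

The proof of Theorem 1.2 has three steps.

First, we use the density of flat twist tori from [CF] to put $\gamma$ in general position with respect to a second pants decomposition. Twisting about the latter produces, approximately, a translated lattice of length vectors in a cone around $\mathbf u$. This solves the problem with bounded error.

Second, we replace four of the cyclic twist groups by positive semigroups of mapping classes of one-holed tori. The cuff lengths remain almost linear in the twist parameters and in the lengths of a pair of generators of each torus.

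Third, we prove that these pairs of lengths form a Gowers uniform subset of the plane. This allows us to solve the resulting linear inequalities.

**Remark 1.4.** The use of four disjoint tori is the reason for assuming $g\ge4$. We do not prove (1)$\Rightarrow$(2) in genus two or three, and we do not obtain an asymptotic count of the decompositions that we construct.

### 1.1. Context: values of length functions

Mirzakhani determined the distribution of $\mathcal L_\gamma(X)$ in boxes of side comparable to $L$ [Mi]. Arana-Herrera [AH] and Liu [Li] extended this to all multicurves. For the total length, Eskin, Mirzakhani and Mohammadi proved a power saving [EMM2]. On the flat side, Chaika and Khalil gave criteria for the twist tori of Veech surfaces to become dense with no exceptional times [CK].

Bounded boxes are far below the resolution of these results. There are about $L^{2r}$ decompositions with cuffs of size $L$, so a unit box contains about $L^r$ of them on average. Detecting them by an asymptotic count would require an error smaller than the square root of the main term. Theorem 1.2 is closer in spirit to the Oppenheim conjecture, with an orbit of $\mathrm{Mod}_g$ in place of a lattice and $r$ length functions in place of a quadratic form.

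Our third step follows the scheme of Green and Tao for linear equations [GT2], which Walker adapted to linear inequalities [Wa]. The new input is the uniformity of hyperbolic lengths, proved in §4. It requires no Diophantine assumption on $X$.

## 2. Flat twist tori

In this section we put $\gamma$ in general position. The outcome, Proposition 2.3, is purely topological.

### 2.1. Period coordinates

Let $\mathcal Q$ be the principal stratum of marked quadratic differentials, with no normalization of area. It has local period coordinates in $\mathsf H\oplus i\mathsf H$, where $\mathsf H$ is the anti-invariant real cohomology of the holonomy double cover. The space $\mathsf H$ has dimension $2r$. We write $\omega$ for half the intersection form of the cover.

Suppose that the horizontal foliation of $q\in\mathcal Q$ is a positively weighted pants decomposition $\sum h_j\delta_j$. Its cylinders define classes $[\delta_j]\in\mathsf H$ with $\operatorname{Im}q=\sum h_j[\delta_j]$. These classes form a basis of a Lagrangian $P(q)$. Twisting the cylinders translates $\operatorname{Re}q$ by $P(q)$, and changing their heights translates $\operatorname{Im}q$ within $P(q)$. See [CF, §§2.1, 5.1, 6.3].

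Let $\mathcal D(\mathbf u)\subset\mathcal Q$ consist of those $q$ whose horizontal foliation is a positive weighting of an element of $\mathrm{Mod}_g\cdot\gamma$ and whose vector of circumferences is a multiple of $\mathbf u$. We use the following consequence of [EMM1], due to Calderon and Farre.

**Theorem 2.1** ([CF, §5.2]). *If $\nabla_\gamma(\mathbf u)=0$, then $\mathcal D(\mathbf u)$ is dense in $\mathcal Q$.*

### 2.2. A linear chart

We use the constructions of Thurston and Penner [Pe]. Let $\alpha$ be any pants decomposition. Replace its curves one at a time: choose $\beta_k$ crossing $\alpha_k$ and disjoint from $\beta_1,\dots,\beta_{k-1},\alpha_{k+1},\dots,\alpha_r$. The matrix $\Omega=(i(\alpha_j,\beta_k))$ is triangular and invertible. In particular $\alpha$ and $\beta$ have no curve in common, so they fill.

Tile $S$ by unit squares with coordinates $(\xi,\eta)$, one square for each crossing. The form $d\xi$ on the squares along $\alpha_j$ and the form $d\eta$ on the squares along $\beta_k$ define anti-invariant classes with $\omega([\alpha_j],[\beta_k])=\Omega_{jk}$. These span a symplectic space of dimension $2r$, which is possible only in the principal stratum. Thus $\mathsf H=\mathbb R^\alpha\oplus\mathbb R^\beta$.

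For $t\in\mathbb R^\alpha_{>0}$ and $\lambda=(x,y)\in\mathbb R^\alpha_{>0}\times\mathbb R^\beta_{>0}$, define $q(t,\lambda)\in\mathcal Q$ as follows. Replace each square at a crossing of $\alpha_j$ and $\beta_k$ by the parallelogram spanned by $(t_j,x_j)$ and $(0,y_k)$. The result has period coordinates $(t,0)+i\lambda$ and vertical foliation $\sum t_j\alpha_j$.

Its horizontal foliation is $|x_j\,d\xi+y_k\,d\eta|$, which we also call $\lambda$. This foliation is defined on the closed orthant, and $(0,y)$ represents $\sum y_k\beta_k$. We have
$$i(\lambda,\alpha_j)=(\Omega y)_j=\omega([\alpha_j],\lambda),\qquad i(\lambda,\beta_k)=(\Omega^Tx)_k=-\omega([\beta_k],\lambda).\tag{2.1}$$

Let $\mathsf a_j$ and $\mathsf b_k$ be the Dehn twists about $\alpha_j$ and $\beta_k$, of opposite handedness, that act on these foliations by
$$\mathsf a_j:\ x_j\mapsto x_j+(\Omega y)_j,\qquad \mathsf b_k:\ y_k\mapsto y_k+(\Omega^Tx)_k.$$
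It follows that
$$i(\lambda,\mathsf a_j^{-1}\beta_j)=i(\lambda,\beta_j)+\Omega_{jj}\,i(\lambda,\alpha_j).\tag{2.2}$$

**Lemma 2.2.** *Let $\mathcal U$ be a nonempty Zariski open set of Lagrangians of $\mathsf H$. Some product $\psi$ of the $\mathsf a_j$ and $\mathsf b_k$ has a strictly positive matrix and satisfies $\psi\mathbb R^\beta\in\mathcal U$.*

*Proof.* The Zariski closure of the semigroup of such products is a group. It contains all transvections along the vectors $[\alpha_j]$ and $[\beta_k]$. These vectors form a basis with connected intersection graph, so the closure is $\mathrm{Sp}(\mathsf H)$. By connectedness, some product $\psi_0$ has a strictly positive matrix. Take $\psi=\psi_0\psi_1$, where $\psi_1\mathbb R^\beta\in\psi_0^{-1}\mathcal U$. ∎

### 2.3. General position

**Proposition 2.3.** *Suppose $\nabla_\gamma(\mathbf u)=0$, and let $\mathcal U$ be a nonempty Zariski open set of Lagrangians. There are $\gamma'\in\mathrm{Mod}_g\cdot\gamma$ and a basis $[\gamma'_1],\dots,[\gamma'_r]$ of a Lagrangian $P\in\mathcal U$ such that:*

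1. *$i(\gamma'_k,\alpha_j)=\omega([\alpha_j],[\gamma'_k])$ and $i(\gamma'_k,\beta_j)=-\omega([\beta_j],[\gamma'_k])$;*
2. *equation (2.2) holds with any $\gamma'_k$ in place of $\lambda$;*
3. *the matrix $A=(i(\gamma'_k,\alpha_j))_{k,j}$ is invertible, and $\mathbf u=At$ for some $t\in\mathbb R^r_{>0}$.*

*Proof.* Shrink $\mathcal U$ so that its elements are transverse to $\mathbb R^\alpha$, and take $\psi$ from Lemma 2.2. Put $e_k=\psi[\beta_k]$ and $P_0=\psi\mathbb R^\beta$. The differential $q_0=q(\mathbf 1,\sum y_ke_k)$ has horizontal foliation $\sum y_k\psi\beta_k$, and $P(q_0)=P_0$. Its circumferences do not depend on $y$. Choose $y$ so that each height equals the corresponding circumference.

Let $\mathcal F$ be the closure of $\{(q,P(q)):q\in\mathcal D(\mathbf u)\}$ in the bundle of Lagrangians over $\mathcal Q$. It is invariant under $\mathrm{Mod}_g$ and under parallel transport along the horocycle flow. Its fiber over $q_0$ is nonempty, by Theorem 2.1 and compactness of the Lagrangian Grassmannian.

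The time-one horocycle map moves $q_0$ by the multitwist about $\psi\beta$. So the fiber over $q_0$ is invariant under $1+\mathsf N$, where
$$\mathsf Nv=\pm\sum_k\omega(v,e_k)e_k.$$
The kernel and the image of $\mathsf N$ both equal $P_0$.

Let $P'$ belong to this fiber. If $v$ and $\mathsf Nv$ both lie in $P'$, then $\sum\omega(v,e_k)^2=0$, so $\mathsf Nv=0$. Hence the sum $(P'\cap P_0)+\mathsf NP'$ is direct, and it equals $P_0$ by dimension. Therefore $(1+n\mathsf N)P'\to P_0$, and $(q_0,P_0)\in\mathcal F$.

Choose $q\in\mathcal D(\mathbf u)$ with $(q,P(q))$ very close to $(q_0,P_0)$. Then $P=P(q)$ lies in $\mathcal U$. By transversality, a small twist of the cylinders of $q$ moves its real part into $\mathbb R^\alpha$. We obtain a differential $q(t,\lambda)\in\mathcal D(\mathbf u)$. Let $\gamma'$ be its horizontal pants decomposition.

Differentiating (2.1) and (2.2) with respect to the heights of the cylinders gives (1) and (2). By (1) and transversality, $A$ is invertible. The vector of circumferences is $At$, and rescaling $t$ gives (3). ∎

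## 3. Lengths of twisted curves

### 3.1. Linearization

Fix $s\in\{0,4\}$. Suppose that for each $j\le s$ the curve $\alpha_j$ lies in a one-holed torus $Y_j$ bounded by another curve of $\alpha$, and that $\beta_j\subset Y_j$ meets $\alpha_j$ once. Let $\mathcal S_j$ be the monoid generated by $\mathsf a_j$ and $\mathsf b_j$.

Choose generators $a,b$ of $\pi_1(Y_j)$, based on the boundary and freely homotopic to $\alpha_j,\beta_j$, so that the boundary is $aba^{-1}b^{-1}$ and
$$\mathsf a_j(a,b)=(a,ba),\qquad\mathsf b_j(a,b)=(ab,b).$$
For $\phi\in\mathcal S_j$ put $(U,V)=(\phi a,\phi b)$. Multiplying $\phi$ on the right by a generator replaces $(U,V)$ by $(U,VU)$ or $(UV,V)$. So $U$ and $V$ are positive words, and if $\phi\neq1$ then one is a suffix of the other. Their attracting fixed points are infinite positive words. Their repelling fixed points lie in the disjoint compact set of infinite negative words.

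A hyperbolic element $G\in\mathrm{SL}_2\mathbb R$ of translation length $\ell$ can be written
$$G=\pm\big(e^{\ell/2}\Pi_G+e^{-\ell/2}(1-\Pi_G)\big),\tag{3.1}$$
where $\Pi_G$ projects onto the attracting line along the repelling line. When $U$ and $V$ are both long, their repelling points are close, so $\operatorname{tr}(\Pi_U\Pi_V)$ is close to $1$. Thus
$$\ell_X(UV)=\ell_X(U)+\ell_X(V)+o(1)\quad\text{as }\min(\ell_X(U),\ell_X(V))\to\infty.\tag{3.2}$$

**Lemma 3.1.** *Let $X\in\mathcal T_g$, and let $c$ be a simple closed curve satisfying (2.2) for all $j\le s$. There is $\kappa=\kappa(X,c)$ with the following property. As $m\to\infty$, uniformly over*
$$\phi=\phi_1\cdots\phi_s\prod_{j>s}\mathsf a_j^{n_j},\qquad\phi_j\in(\mathsf a_j\mathsf b_j)^m\mathcal S_j,\quad n_j\ge m,$$
*we have*
$$\ell_X(\phi c)=\sum_{j\le s}\big(i(c,\beta_j)\ell_X(\phi_j\alpha_j)+i(c,\alpha_j)\ell_X(\phi_j\beta_j)\big)+\sum_{j>s}i(c,\alpha_j)\,n_j\ell_X(\alpha_j)+\kappa+o(1).$$

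*Proof.* Cut $c$ into essential arcs along $\bigcup_{j>s}\alpha_j$. An arc in $Y_j$ of homology class $p[a]+p'[b]$ meets $\beta_j$, $\alpha_j$ and $\mathsf a_j^{-1}\beta_j$ in $|p|$, $|p'|$ and $|p+p'|$ points respectively. By (2.2), every such arc has $pp'\ge0$.

After sliding its endpoints and possibly reversing it, the arc is therefore the image of $a$ or $b$ under an element of $\mathcal S_j$. So, up to powers of the boundary, it is a positive word or the inverse of one. In total these words contain $i(c,\beta_j)$ letters $a^{\pm1}$ and $i(c,\alpha_j)$ letters $b^{\pm1}$.

To obtain $\phi c$, substitute $U,V$ for $a,b$ in these words, and insert $\alpha_j^{\pm n_j}$ at each crossing with $\alpha_j$ for $j>s$. The holonomy of $\phi c$ is thus a cyclic product $G_1M_1\cdots G_NM_N$. The $M_k$ are fixed, and each $G_k$ is one of the $U^{\pm1}$, $V^{\pm1}$ or $\alpha_j^{\pm n_j}$.

Write $(U_m,V_m)$ for the pair belonging to $(\mathsf a_j\mathsf b_j)^m$. Then $U$ begins with $U_m$, the word $V$ begins with $V_m$, and both end with $V_m$. Hence the fixed points of $U$ and $V$ converge uniformly as $m\to\infty$, and each $\Pi_{G_k}$ tends to a projection $\Pi_k$. By (3.1), the lemma holds with
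$$\kappa=2\log|\operatorname{tr}(\Pi_1M_1\cdots\Pi_NM_N)|,$$
provided that this trace is nonzero.

The trace vanishes only if some $M_k$ takes the image of $\Pi_{k+1}$ to the kernel of $\Pi_k$. There are three kinds of adjacent factors.

- For two letters of the same word, one of the two points is a positive word and the other is a negative word.
- For a letter and a boundary twist, one point is a positive or negative word and the other is $(aba^{-1}b^{-1})^{\pm\infty}$.
- For two twists joined by an essential arc, the points are endpoints of distinct lifts of curves of $\alpha$.

In each case the points differ. Finally, if $c\subset Y_j$ then $c$ is a cyclic positive word and only the first case occurs. If $c=\alpha_j$ with $j>s$, there is nothing to prove. ∎

### 3.2. Moving the base surface

The lengths $\ell_X(\alpha_j)$ may satisfy rational relations. We remove the relevant ones by changing the marking, which does not affect $\mathcal L_\gamma(X)$.

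**Lemma 3.2.** *Let $X\in\mathcal T_g$ and $\varepsilon>0$, and let $\tau=(\tau_j)_{j>s}$ have nonzero real entries. There is $X'\in\mathrm{Mod}_g\cdot X$ such that, with $D_j=\ell_{X'}(\alpha_j)$, every ray $\{z\tau:z\ge z_0\}$ is $\varepsilon$-dense in $\prod_{j>s}\mathbb R/D_j\mathbb Z$.*

*Proof.* There is a constant $C=C(r)$ such that it suffices to arrange
$$\sum_j k_j\tau_j/D_j\ne0\quad\text{for all nonzero integer vectors $k$ with }|k_j|\le CD_j/\varepsilon.\tag{3.3}$$
Indeed, take a Schwartz function that has compactly supported Fourier transform and positive integral, and is nonpositive outside the unit ball. Rescale it to any given $\varepsilon$-ball and periodize it. By (3.3), the resulting trigonometric polynomial has positive mean along the ray, so the ray enters the ball.

We choose the $D_j$ in order. Once the earlier ones are fixed, the cases of (3.3) whose last nonzero entry is $k_j$ hold as soon as $D_j$ avoids a certain finite union of cyclic subgroups of $\mathbb R$.

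Let $c$ cross $\alpha_j$ and miss the other curves of $\alpha$. Twisting about $c$ preserves the other lengths. The sequence $d_n=\ell(T_c^n\alpha_j)$ is strictly convex [Ke] and has bounded increments, so its increments converge.

Suppose all the $d_n$ lay in the finite union. By van der Waerden's theorem, there would be arbitrarily large $n$ and bounded $h\ge1$ with $d_{n-h},d_n,d_{n+h}$ in one of the subgroups. Then $d_{n-h}-2d_n+d_{n+h}$ would be a positive element of that subgroup tending to zero, which is impossible. ∎

### 3.3. Equal cuff lengths

*Proof of Theorem 1.1.* We first find one nearly equilateral decomposition. We then lengthen all of its cuffs by a common, adjustable amount.

Take $s=0$ and $\mathbf u=\mathbf 1$. Proposition 2.3 gives $\gamma'$ and $t\in\mathbb R^r_{>0}$ with $At=\mathbf 1$. By Lemma 3.1, twisting $\gamma'$ about $\alpha$ produces the length vectors $A(n_jD_j)_j+\boldsymbol\kappa+o(1)$.

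Apply Lemma 3.2 with $\tau=t$, and with a precision that is small in terms of $A$ and $\varepsilon$. Since $A$ is invertible, we obtain a decomposition $\delta$ of type $\gamma$ whose length vector $(d_1,\dots,d_r)$ is within $\varepsilon/2$ of $z\mathbf 1+(2\varepsilon,0,\dots,0)$ for some $z$. Then
$$|d_j-d_k|\le3\varepsilon\quad\text{for all }j,k,\qquad d_1\neq d_2.$$

There is a simple closed curve $w$ meeting each $\delta_k$ exactly twice. To build it, take three disjoint arcs joining distinct boundary components in each pair of pants, and glue them across the cuffs. If the two strands crossing some cuff belong to different components, a half twist merges them. When no such cuff remains, the result is connected.

Put $T^n=\prod T_{\delta_j}^{n_j}$ and $w_n=T^nw$, and let all $n_j\to\infty$. By Lemma 3.1,
$$\ell_X(w_n)=2\sum_j n_jd_j+\kappa+o(1).$$

The curve $T^nT_w\delta_k=T_{w_n}\delta_k$ has holonomy $G_1G_2G$. Here $G$ represents $\delta_k$, and $G_1,G_2$ are conjugates of $w_n^{\pm1}$ whose axes cross a fixed segment of the axis of $G$. The curves $w_n$ spiral onto all the cuffs in the same sense. Hence the oriented axes of $G_1$ and $G_2$ both converge to that of $G^{\pm1}$, with a sign that depends only on the handedness of the twists. By (3.1),
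$$\ell_X(T^nT_w\delta_k)=2\ell_X(w_n)\pm d_k+o(1)=4\sum_jn_jd_j+2\kappa\pm d_k+o(1),$$
with the same sign for every $k$.

Since $0<|d_1-d_2|\le3\varepsilon$, the sums $\sum n_jd_j$ with all $n_j\ge m$ come within $3\varepsilon$ of every sufficiently large number. So for every large $L$, some $T^nT_w\delta$ has all its cuff lengths within $20\varepsilon$ of $L$. ∎

## 4. Pairs of lengths on a one-holed torus

Fix $X$, one of the tori $Y_j$, and an element $\phi_0\in\mathcal S_j$. Identify $H_1(Y_j;\mathbb Z)$ with $\mathbb Z^2$ using the basis $\phi_0a,\phi_0b$.

The length of the simple geodesic in a primitive class extends to a norm $\ell$ on $\mathbb R^2$, as observed by McShane and Rivin [MR]. The triangle inequality follows by resolving crossings. It is strict for two curves that meet once, so the norm is strictly convex.

Let $\mathcal N$ be the monoid of matrices in $\mathrm{SL}_2\mathbb Z$ with nonnegative entries. For $M\in\mathcal N$ with rows $p,p'$, define the column vector
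$$v(M)=(\ell(p),\ell(p'))^T.$$
These are exactly the pairs $(\ell_X(\phi\alpha_j),\ell_X(\phi\beta_j))$ with $\phi\in\phi_0\mathcal S_j$.

Fix $E\in\mathcal N$ and a compact set $K\subset\mathbb R^2_{>0}$. As $L\to\infty$,
$$\begin{aligned}v(M)\in LK&\implies v(EM)=Ev(M)+o(1),\\ v(M)\in E(LK)&\implies E^{-1}M\in\mathcal N\ \text{ and }\ v(E^{-1}M)=E^{-1}v(M)+o(1).\end{aligned}\tag{4.1}$$
It is enough to check this for the two elementary generators. The first line is (3.2). For the second, write $M=E'M'$ with $E'$ elementary and $M'\in\mathcal N$. The entries of $v(M)$ differ by an amount comparable to $L$, so both rows of $M'$ are long by the triangle inequality. Now (3.2) applies, and it forces $E'=E$.

### 4.1. Close pairs

**Lemma 4.1.** *For compact $K\subset\mathbb R^2_{>0}$, there are $O(L^2)$ pairs $M,\tilde M\in\mathcal N$ with $v(M),v(\tilde M)\in LK$ and $|v(M)-v(\tilde M)|\le2$.*

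*Proof.* All rows have size comparable to $L$. So the first row $p$ determines $M$ up to $O(1)$ choices, and there are $O(L^2)$ matrices $M$. For $k=1,2$,
$$|p_k\ell(p')-p'_k\ell(p)|\le\ell(p_kp'-p_k'p)=O(1),$$
because $\det M=1$. Thus the columns of $M$ lie within $O(1/L)$ of the line $\mathbb Rv(M)$. Applying this to $\tilde M$, we see that its columns lie within $O(1)$ of the same line. The entries of $\Psi=M^{-1}\tilde M$ are determinants of pairs of these columns, so $\|\Psi\|=O(L)$.

Matrices $\Psi$ of bounded norm contribute $O(L^2)$ pairs. Now fix $\Psi$ of large norm $R$. Write $p$ as a multiple of $(\theta,1-\theta)$, and put
$$f(\theta)=\ell\big((\theta,1-\theta)\Psi\big),\qquad f_0(\theta)=\ell(\theta,1-\theta).$$
The first row of $\tilde M$ is $p\Psi$, so $f(\theta)=f_0(\theta)+O(1/L)$.

In particular $f(\theta)\asymp1$. Hence $\theta$ is within $O(1/R)$ of the parameter $\theta_*$ of the direction most contracted by $\Psi$, and $f(\theta_*)=O(1/R)$. By convexity, two solutions $\theta_1,\theta_2$ on the same side of $\theta_*$ satisfy
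$$|f(\theta_1)-f(\theta_2)|\gg R\,|\theta_1-\theta_2|.$$
Since $f_0$ is Lipschitz and $R$ is large, the solutions lie in two intervals of length $O(1/(RL))$.

Distinct primitive vectors of size $O(L)$ have parameters $\gg L^{-2}$ apart. So $\Psi$ contributes $O(L/R)$ pairs. There are $O(R^2)$ elements of $\mathrm{SL}_2\mathbb Z$ of norm at most $R$, and summing over dyadic $R=O(L)$ completes the proof. ∎

**Lemma 4.2.** *Every sequence $L_k\to\infty$ has a subsequence along which $L_k^{-2}\sum_M\delta_{v(M)/L_k}$ converges vaguely on $\mathbb R^2_{>0}$ to $c_0\,\mathrm{Leb}$, for some $c_0>0$.*

*Proof.* By Lemma 4.1, subsequential limits exist and have locally square integrable densities. They are nonzero, because $\gg L^2$ matrices have both rows of size comparable to $L$. By (4.1), the density is invariant under both elementary generators. The Euclidean algorithm on $\mathbb R^2_{>0}$ is ergodic for Lebesgue measure (see [MN]), so the density is constant. ∎

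We fix such a subsequence for the rest of this section.

### 4.2. Nilmanifolds

We begin with phases that involve a single length.

**Lemma 4.3.** *Let $d\ge1$, and let $b_k$ be real numbers with $|b_k|L_k^d\to\infty$ and $b_kL_k^{d-1}=O(1)$. Then the points $(p/L_k,\ b_k\ell(p)^d)$, for $p\in\mathbb Z^2$, equidistribute in $\mathbb R^2\times\mathbb R/\mathbb Z$.*

*Proof.* We may assume $b_kL_k^{d-1}\to b$. If $b=0$, the phase varies by $o(1)$ on unit squares. We may then replace the sum over $p$ by an integral and integrate radially.

Suppose $b\ne0$, and let $y$ be a point of differentiability of $\ell$. By convexity, the increment of the phase from $\lfloor L_ky\rfloor$ along a fixed vector $e\in\mathbb Z^2$ tends to $\langle\xi(y),e\rangle$, where
$$\xi(y)=d\,b\,\ell(y)^{d-1}\operatorname{grad}\ell(y).$$
By strict convexity, $\xi(y)\in\mathbb Q^2$ only on countably many rays. Off these rays, the numbers $\langle\xi(y),e\rangle$ equidistribute modulo one as $e$ ranges over large boxes. Integrating over $y$ proves the lemma. ∎

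Let $G$ be a simply connected nilpotent Lie group with a lattice $\Gamma$ and a right-invariant Riemannian metric. A map into $G$ is **polynomial** if it is polynomial in exponential coordinates. A **horizontal character** is a continuous homomorphism $\chi:G\to\mathbb R$ with $\chi(\Gamma)\subset\mathbb Z$. We write $\Delta$ for the forward difference.

**Theorem 4.4** ([GT3, Theorem 2.9]). *Let $f$ be a Lipschitz function of mean zero on $G/\Gamma$, let $\epsilon>0$, and fix a degree bound. There are a constant $C$ and a finite set $\Xi$ of nonzero horizontal characters with the following property. If $\mathsf g:\mathbb Z\to G$ is polynomial within that degree bound and*
$$\Big|\frac1J\sum_{n=1}^Jf(\mathsf g(n)\Gamma)\Big|>\epsilon,$$
*then some $\chi\in\Xi$ satisfies $\|\Delta^d(\chi\circ\mathsf g)(0)\|_{\mathbb R/\mathbb Z}\le C/J$ for all $d\ge1$.*

The next proposition is the main point of this section.

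**Proposition 4.5.** *Let $\mathsf g_k:\mathbb R^2\to G$ be polynomial maps of bounded degree. Suppose that for each $R$ they are Lipschitz on $\{|y|\le RL_k\}$, uniformly in $k$. Then for every $F\in C_c(\mathbb R^2_{>0}\times G/\Gamma)$,*
$$\sum_{M\in\mathcal N}F\Big(\frac{v(M)}{L_k},\mathsf g_k(v(M))\Gamma\Big)=c_0\int F\Big(\frac y{L_k},\mathsf g_k(y)\Gamma\Big)dy+o(L_k^2).$$

*Proof.* We induct on $\dim G$, starting from Lemma 4.2. We may pass to subsequences freely. After multiplying on the right by elements of $\Gamma$, we may assume that $\mathsf g_k(0)$ is bounded. For a horizontal character $\chi$, put $Q_{\chi,k}(y)=\chi(\mathsf g_k(L_ky))$.

*Step 1: reduction.* Suppose that for some $\chi\ne0$ the polynomials $Q_{\chi,k}$ converge to some $Q$ along a subsequence. Choose $Z$ with $\chi(\exp Z)=1$, and write
$$\mathsf g_k=\exp(\chi(\mathsf g_k)Z)\,\mathsf g'_k.$$
The maps $\mathsf g_k'$ take values in $\ker\chi$ and satisfy the same hypotheses. The inductive hypothesis, applied to the function $F(y,\exp(Q(y)Z)\,\cdot\,)$, finishes this case.

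Otherwise, a diagonal argument gives the following for every $\chi\ne0$. There is $d=d(\chi)\ge1$ such that the homogeneous parts of $Q_{\chi,k}$ of degree greater than $d$ are bounded. The part $Q^{(d)}_{\chi,k}$ of degree $d$ tends to infinity, and after normalization it converges to a nonzero form $Q_\chi$. By the Lipschitz hypothesis, $Q^{(d)}_{\chi,k}=O(L_k)$.

Let $h$ be Lipschitz with compact support in $\mathbb R^2_{>0}$, and let $f$ be Lipschitz with mean zero on $G/\Gamma$. By Lemma 4.2 it suffices to show that
$$\sum_Mh(v(M)/L_k)\,f(\mathsf g_k(v(M))\Gamma)=o(L_k^2),\tag{4.2}$$
and that the corresponding integral is $o(L_k^2)$. Fix $\epsilon>0$, and take $C$ and $\Xi$ from Theorem 4.4. Then fix a large integer $J$. We use the $\ell^1$ norm on $\mathbb R^2$, and suppose that $h$ is supported in $\{|v|\le R\}$.

*Step 2: progressions.* For $E\in\mathcal N$ define
$$\mathcal C_E=E\{(x,y):y>J^2x>0\},\qquad e=E\begin{pmatrix}0\\1\end{pmatrix},\qquad\Sigma=E\begin{pmatrix}1&0\\1&1\end{pmatrix}E^{-1}.$$
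Any two cones $\mathcal C_E$ are nested or disjoint. Almost every ray lies in arbitrarily narrow ones, since almost every continued fraction has unbounded partial quotients at both even and odd places. So we can choose finitely many disjoint cones $\mathcal C_E$ that cover the support of $h$ up to area $\epsilon$ and satisfy $Q_\chi(e)\ne0$ for all $\chi\in\Xi$.

For $v=E(x,y)^T\in\mathcal C_E$ and $1\le n\le J$ we have
$$\Sigma^nv=v+nxe,\qquad|xe|\le|v|/J^2.$$
The triangle $\mathcal C_E\cap\{|v|\le RL_k\}$ has area $x_0y_0/2$, where
$$x_0=RL_k/|E(1,J^2)^T|,\qquad y_0=RL_k/|e|.$$
On this triangle $x\le x_0$ and $y\le y_0$. The part of it outside $\Sigma^n\mathcal C_E$ has relative area $O(1/J)$.

By (4.1) and Lemma 4.2, the map $\Sigma^n$ matches the points $v(M)$ in $\mathcal C_E$ with those in $\Sigma^n\mathcal C_E$. The matching has error $o(1)$, with $o(L_k^2)$ exceptions near the support of $h(\cdot/L_k)$. Since the $\mathsf g_k$ are uniformly Lipschitz, we may restrict (4.2) to our cones and replace $f(\mathsf g_k(v)\Gamma)$ there by
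$$\frac1J\sum_{n=1}^Jf\big(\mathsf g_k(v+nxe)\Gamma\big).\tag{4.3}$$
The total cost is $O(\epsilon+1/J)L_k^2$.

*Step 3: most progressions equidistribute.* Call $v$ *bad* if (4.3) exceeds $\epsilon$ in absolute value. For a bad point, Theorem 4.4 gives some $\chi\in\Xi$. Consider the $d$-th difference along the progression, where $d=d(\chi)$.

The homogeneous parts of degree less than $d$ contribute nothing. Those of degree greater than $d$ contribute $O_\chi(J^{-2d})$. Hence
$$\|b_kx^d\|_{\mathbb R/\mathbb Z}\le C'/J,\qquad\text{where }b_k=d!\,L_k^{-d}Q^{(d)}_{\chi,k}(e).\tag{4.4}$$
Here $C'$ does not depend on $J$ or on the cones. Since $Q_\chi(e)\neq0$, the sequence $b_k$ satisfies the hypotheses of Lemma 4.3.

With $o(L_k^2)$ exceptions, a point $v(M)$ of the triangle has $x=\ell(p)+o(1)$, where $p$ is the first row of $E^{-1}M$. The function $b_kx^d$ has bounded derivative, so this error is harmless. Each $p$ arises from $O(y_0/\ell(p))$ matrices $M$, and
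$$\sum_{0<\ell(p)\le x_0+1}\frac{y_0}{\ell(p)}=O(x_0y_0).$$
By Lemma 4.3, imposing (4.4) multiplies this sum by a factor that is asymptotically at most $2C'/J$.

The triangles are disjoint, so there are $O(|\Xi|C'L_k^2/J)$ bad points in all. Letting $J\to\infty$ and then $\epsilon\to0$ proves (4.2). The integral is treated in the same way, using that $\Sigma$ preserves area and that $b_kx^d$ equidistributes for Lebesgue measure. ∎

Let $\mathrm{Poly}(G)$ be the group of polynomial maps $\mathbb R^2\to G$ adapted to the lower central series. By a **nilsequence** we mean a sequence of functions $n\mapsto F(\mathsf g_k(n)\Gamma)$ on $\mathbb Z^2$, where $G/\Gamma$ and the continuous function $F$ are fixed and the $\mathsf g_k\in\mathrm{Poly}(G)$ are arbitrary.

Fix $0<\rho\le1$, and put
$$N_k=L_k/\rho,\qquad\nu(n)=\#\{M\in\mathcal N:\lfloor v(M)/\rho\rfloor=n\}.$$

**Corollary 4.6.** *Let $\mathsf B\subset\mathbb R^2_{>0}$ be a compact box. The mean of $\nu^2$ on $\mathbb Z^2\cap N_k\mathsf B$ is bounded. For every nilsequence, the mean of $(\nu(n)-c_0\rho^2)F(\mathsf g_k(n)\Gamma)$ on this set tends to zero.*

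*Proof.* The first assertion is Lemma 4.1. For the second we use a standard suspension; compare [GTZ, Appendix C].

The group $\tilde G=\mathrm{Poly}(G)\rtimes\mathbb R^2$, with $\tau_y\mathsf g\tau_y^{-1}=\mathsf g(\cdot+y)$, is simply connected and nilpotent. It contains the lattice $\tilde\Gamma=\{\mathsf g:\mathsf g(\mathbb Z^2)\subset\Gamma\}\rtimes\mathbb Z^2$. Define $\tilde F(\tau_y\mathsf g\tilde\Gamma)=F(\mathsf g(0)\Gamma)$ for $y\in[0,1)^2$. Then
$$\tilde F(\tau_{y/\rho}\,\mathsf g_k\tilde\Gamma)=F\big(\mathsf g_k(\lfloor y/\rho\rfloor)\Gamma\big)\quad\text{for all }y\in\mathbb R^2.$$
The maps $y\mapsto\tau_{y/\rho}\mathsf g_k$ are polynomial of bounded degree. They are uniformly Lipschitz because the metric is right-invariant. So Proposition 4.5 applies.

The function $\tilde F$ is discontinuous only over the grid lines, and the indicator of $\mathsf B$ only on its boundary. Small neighborhoods of these sets have small Lebesgue measure, so we conclude by approximating from above and below with continuous functions. ∎

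## 5. Arbitrary length vectors

### 5.1. Linear patterns

We now take four tori $Y_1,\dots,Y_4$, with counting functions $\nu_1,\dots,\nu_4$ as in Corollary 4.6. Fix a sequence $L_k$ along which Lemma 4.2 holds for all four.

We use the inverse theorem for the Gowers $U^3$ norm ([GT1, Theorem 12.8]; see also [GT2, §8]). It says that a function on an interval of $\mathbb Z$, bounded by $1$ and of $U^3$ norm at least $\delta$, has correlation at least $c(\delta)$ with some $F(\mathsf g^nx)$. Here the nilmanifold comes from a finite list depending on $\delta$, and $F$ has Lipschitz norm $O_\delta(1)$. The same holds on boxes of side comparable to $N$ in $\mathbb Z^2$: apply the theorem after the embedding $(n_1,n_2)\mapsto n_1+\lceil CN\rceil n_2$, which preserves parallelepipeds when $C$ is large.

**Proposition 5.1.** *Suppose we are given:*

- *linear maps $\pi_1,\dots,\pi_4:\mathbb Z^4\to\mathbb Z^2$ such that $(\pi_i,\pi_j)$ is injective for $i\ne j$;*
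- *points $n_{j,k}\in\mathbb Z^2$ with $n_{j,k}/N_k\to v_j^*\in\mathbb R^2_{>0}$;*
- *a homomorphism $\Theta$ from $\mathbb Z^4$ to a torus, and an open set $O$ meeting its image;*
- *a cube $\mathsf Q\subset\mathbb R^4$ centered at the origin.*

*Then for all large $k$ there is $z\in\mathbb Z^4\cap N_k\mathsf Q$ with $\Theta(z)\in O$ and $\nu_j(n_{j,k}+\pi_jz)>0$ for $j=1,\dots,4$.*

*Proof.* Suppose this fails for infinitely many $k$, and fix a nonprincipal ultrafilter on those $k$. We work with Loeb measures, as in [Sz]. Shrink $\mathsf Q$ so that $v_j^*+\pi_j\mathsf Q$ lies in the interior of a compact box $\mathsf B_j\subset\mathbb R^2_{>0}$.

On the ultraproduct of the sets $\mathbb Z^2\cap N_k\mathsf B_j$, let $\mathcal Z_j$ be the $\sigma$-algebra generated by the limits of nilsequences. These limits form an algebra, so they are dense in $L^2(\mathcal Z_j)$. By Corollary 4.6, the limit of $\nu_j$ is square integrable and $\mathbb E(\nu_j\mid\mathcal Z_j)$ is a positive constant. Hence $\nu_j$ cannot vanish on a set of positive measure in $\mathcal Z_j$. It follows that
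$$f_j=\mathbb E(1_{\nu_j>0}\mid\mathcal Z_j)>0\quad\text{almost everywhere}.$$
The function $1_{\nu_j>0}-f_j$ is almost everywhere the limit of a sequence of bounded functions. It is orthogonal to all nilsequences, so by the inverse theorem their $U^3$ norms tend to zero along the ultrafilter.

Choose a continuous function $h\ge0$ supported in $O$ that is positive somewhere on the image of $\Theta$. By Weyl's theorem, $h\circ\Theta$ has positive mean. For bounded measurable $F_j$, consider
$$\Lambda(F_1,\dots,F_4)=\int h(\Theta z)\prod_jF_j(n_{j,k}+\pi_jz)\,dz,$$
where the integral is over the ultraproduct of the sets $\mathbb Z^4\cap N_k\mathsf Q$. Each $\pi_j$ has rank two, so the maps $z\mapsto n_{j,k}+\pi_jz$ pull null sets back to null sets. Thus $\Lambda$ is well defined, and $\Lambda(f_1,\dots,f_4)>0$.

We claim that $\Lambda$ vanishes if one argument, say $F_1$, has $U^3$ norm zero. Approximate $h\circ\Theta$ by a combination of characters. Every character of $z$ is a product of characters of $\pi_2z$ and $\pi_3z$, so it can be absorbed into $F_2$ and $F_3$.

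Next pass to $(\mathbb Z/p)^4$, for a prime $p$ that is a large bounded multiple of $N_k$ in size. Approximate the indicator of $N_k\mathsf Q$ in $L^1$ by a bounded combination of characters, and absorb these in the same way. Modulo $p$, the map $\pi_1$ takes each of $\ker\pi_2,\ker\pi_3,\ker\pi_4$ isomorphically onto $(\mathbb Z/p)^2$. Applying the Cauchy–Schwarz inequality once along each kernel bounds the average by a constant times $\|F_1\|_{U^3}$. This proves the claim.

Therefore $\Lambda(1_{\nu_1>0},\dots,1_{\nu_4>0})=\Lambda(f_1,\dots,f_4)>0$. This contradicts the choice of the ultrafilter. ∎

### 5.2. Proof of the main theorem

*Proof of Theorem 1.2, (1)$\Rightarrow$(2).* Since $g\ge4$, we can choose $\alpha$ and $\beta$ as in §3.1 with $s=4$. For a pants decomposition $\gamma'$ and a curve $c$, write $i(\gamma',c)\in\mathbb Z^r$ for the vector of intersection numbers. Define $W:(\mathbb R^2)^4\times\mathbb R^{r-4}\to\mathbb R^r$ by
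$$W(v,t)=\sum_{j\le4}\big(v_{j1}\,i(\gamma',\beta_j)+v_{j2}\,i(\gamma',\alpha_j)\big)+\sum_{j>4}t_j\,i(\gamma',\alpha_j).$$

**Claim 5.2.** *We can choose $\gamma'\in\mathrm{Mod}_g\cdot\gamma$, with every component satisfying (2.2), so that:*

1. *$W$ is surjective, and $\mathbf u=W(v^*,t^*)$ for a point with all coordinates positive;*
2. *$\ker W$ is parametrized by $z\mapsto(\pi_1z,\dots,\pi_4z,\tau z)$ for $z\in\mathbb R^4$, where the $\pi_j$ are integer matrices, each $(\pi_i,\pi_j)$ with $i\neq j$ is injective, and no coordinate of $\tau$ vanishes identically.*

*Proof.* For $k\le4$ we have $\Omega_{jk}=\delta_{jk}$ for all $j$. So $[\beta_1],\dots,[\beta_4]$ are the first four vectors of the basis of $\mathbb R^\beta$ dual to the $[\alpha_j]$. In these bases, a Lagrangian transverse to $\mathbb R^\alpha$ has the form $\{(Bz,-z):z\in\mathbb R^r\}$ with $B$ symmetric.

Let $\mathcal U$ be the nonempty Zariski open set on which $B_{j1}\ne0$ for all $j>4$ and
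$$B_{ik}B_{jl}\ne B_{il}B_{jk}\quad\text{whenever }\{i,j,k,l\}=\{1,2,3,4\}.$$
Take $\gamma'$ and $P\in\mathcal U$ from Proposition 2.3.

Part (3) of that proposition shows that $W$ is surjective. It also gives a preimage of $\mathbf u$ with all $v_{j1}=0$ and all other coordinates positive. Since $A$ is invertible, we can perturb this preimage to make the $v_{j1}$ positive too.

By part (1), $W(v,t)=0$ if and only if
$$\sum_{j\le4}\big(v_{j2}[\alpha_j]-v_{j1}[\beta_j]\big)+\sum_{j>4}t_j[\alpha_j]\in P^\perp=P.$$
This says that $v_j=(z_j,(Bz)_j)$ for $j\le4$ and $t_j=(Bz)_j$ for $j>4$, for some $z\in\mathbb R^4\times\{0\}$. The conditions defining $\mathcal U$ now give the injectivity and nonvanishing in (2). Since $W$ is integral, this parametrization is rational, and we rescale it to clear denominators. ∎

Let $\varepsilon>0$. It suffices to show that every subsequence of $(\boldsymbol\ell_k)$ has terms within $O_W(\varepsilon)$ of $\mathcal L_\gamma(X)$.

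Choose $z_0\in\mathbb R^4$ such that all entries of $\tau z_0$ are nonzero. By Lemma 3.2 we may change the marking of $X$ so that $\tau(\mathbb R^4)$ is $\varepsilon$-dense in
$$\mathbf T=\prod_{j>4}\mathbb R/D_j\mathbb Z,\qquad D_j=\ell_X(\alpha_j).$$
Fix $\rho\le\min(1,\varepsilon)$ so small that the homomorphism $\Theta=\rho\tau:\mathbb Z^4\to\mathbf T$ has $2\varepsilon$-dense image.

Apply Lemma 3.1 to the components of $\gamma'$. This gives a vector of constants $\boldsymbol\kappa$, and an $m$ for which all the errors are less than $\varepsilon$. Apply §4 to each $Y_j$ with $\phi_0=(\mathsf a_j\mathsf b_j)^m$.

By Claim 5.2 we can solve
$$W(v^{(k)},t^{(k)})=\boldsymbol\ell_k-\boldsymbol\kappa\quad\text{with}\quad(v^{(k)},t^{(k)})/L_k\to(v^*,t^*).$$
Pass to a subsequence along which Lemma 4.2 holds for all four tori and $t^{(k)}$ converges in $\mathbf T$ to some $t^\infty$.

Now apply Proposition 5.1 with $n_{j,k}=\lfloor v^{(k)}_j/\rho\rfloor$ and with $O$ the $3\varepsilon$-ball about $-t^\infty$. Take $\mathsf Q$ so small that $t^*+\tau\mathsf Q$ lies in a compact subset of the positive orthant. For large $k$ we obtain $z$, elements $\phi_j\in(\mathsf a_j\mathsf b_j)^m\mathcal S_j$, and integers $n_j\ge m$ such that
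$$\begin{aligned}(\ell_X(\phi_j\alpha_j),\ell_X(\phi_j\beta_j))&=v_j^{(k)}+\rho\pi_jz+O(\varepsilon)&&(j\le4),\\ n_jD_j&=t_j^{(k)}+\rho(\tau z)_j+O(\varepsilon)&&(j>4).\end{aligned}$$
The terms involving $z$ form an element of $\ker W$. So by Lemma 3.1, the decomposition $\phi_1\cdots\phi_4\prod_{j>4}\mathsf a_j^{n_j}\gamma'$ has length vector $\boldsymbol\ell_k+O_W(\varepsilon)$. ∎

## 6. Degenerate twist tori

It remains to prove Theorem 1.3 and the implication (2)$\Rightarrow$(1) of Theorem 1.2. Throughout this section $g\ge2$.

Let $\mathcal V$ be the set of cyclically ordered quadruples $\zeta$ in $\partial\pi_1S$ that are the vertices of a lift of an ideal quadrilateral complementary to some geodesic lamination. Taking Hausdorff limits shows that $\mathcal V$ is closed in the space of quadruples of distinct points.

Let $d_\zeta(X)$ be the distance between the sides $\zeta_1\zeta_2$ and $\zeta_3\zeta_4$ in the metric $X$. The quadrilateral is regular exactly when $\cosh d_\zeta(X)=3$. We define $\mathcal R_g$ to be the set of $X$ for which this holds for some $\zeta\in\mathcal V$.

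**Lemma 6.1.** *Suppose $X_k\to X$, and that $X_k$ contains a pair of pants with boundary lengths $a_k,b_k,c_k\to\infty$ such that $a_k+b_k-c_k\to2\sigma$. Then $\cosh d_\zeta(X)=1+2e^{-\sigma}$ for some $\zeta\in\mathcal V$.*

*Proof.* The hyperbolic cosine of the length of the seam between the first two cuffs is
$$\frac{\cosh(c_k/2)+\cosh(a_k/2)\cosh(b_k/2)}{\sinh(a_k/2)\sinh(b_k/2)}\longrightarrow1+2e^{-\sigma}.$$
By the same formula, the lengths of the other two seams tend to zero.

Lift the first seam to a fixed compact subset of $\mathbb H^2$. Along a subsequence, the union of the two adjacent hexagons converges to an ideal quadrilateral. Its sides are leaves of a Hausdorff limit of the cuffs, and its interior misses that limit. ∎

**Lemma 6.2.** *For every $X$, the set $\{d_\zeta(X):\zeta\in\mathcal V\}$ has Hausdorff dimension zero. The set $\mathcal R_g$ is closed and has Hausdorff dimension at most $6g-7$.*

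*Proof.* Birman and Series [BS] show that the lifts of simple geodesics meeting a compact subset of $\mathbb H^2$ can be covered by $|\log\delta|^{O(1)}$ sets of visual diameter $\delta$. So compact subsets of $\mathcal V$ have box dimension zero. This gives the first assertion.

Let $K\subset\mathcal T_g$ be a closed ball. Using the deck group to move the center of the quadrilateral, we see that membership in $\mathcal R_g$ for points of $K$ is witnessed in a fixed compact set $\mathcal V_0\subset\mathcal V$. Hence $\mathcal R_g$ is closed.

The boundary maps of the surfaces in $K$ are uniformly Hölder, and they extend holomorphically in the parameter to quasi-Fuchsian space [AB]. So on $\mathcal V_0$ the map $\zeta\mapsto d_\zeta$ is Hölder into $C^0(K)$ and continuous into $C^2(K)$.

We claim that $d_\zeta$ has no critical points. Extend the lamination to a lamination $\lambda$ whose complement consists of the quadrilateral and $4g-6$ ideal triangles. Add a diagonal of the quadrilateral to obtain a maximal lamination $\lambda^+$. Both are connected and nonorientable. By Bonahon's dimension formula [Bo], their spaces of transverse cocycles have dimensions $-\chi(\lambda)=6g-7$ and $-\chi(\lambda^+)=6g-6$.

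So the weight of the diagonal is a nonzero linear functional on the cocycles for $\lambda^+$. The shear coordinates of $\lambda^+$ are a local diffeomorphism [Bo, SB]. Hence the shear $\sigma$ along the diagonal has no critical points. Since $\cosh d_\zeta=1+2e^{\pm\sigma}$, the claim follows.

By compactness, each set $\{X\in K:|\cosh d_\zeta(X)-3|\le\delta\}$ with $\zeta\in\mathcal V_0$ is covered by $O(\delta^{-(6g-7)})$ balls of radius $\delta$, uniformly in $\zeta$. The part of $K$ lying over $\mathcal R_g$ is covered by $|\log\delta|^{O(1)}$ of these sets. This proves the dimension bound. ∎

*Proof of Theorem 1.2, (2)$\Rightarrow$(1).* Suppose $\nabla_\gamma(\mathbf u)>0$, and let $a,b,c$ be the boundary length coordinates of a pair of pants for which $a+b=c$ at $\mathbf u$. By Lemma 6.2, there is $\sigma\in\mathbb R$ such that $1+2e^{-\sigma}$ is not of the form $\cosh d_\zeta(X)$.

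Choose $\mathbf w\in\mathbb R^r$ at which $a+b-c=2\sigma$. By Lemma 6.1, the distance from $L\mathbf u+\mathbf w$ to $\mathcal L_\gamma(X)$ is bounded away from zero for large $L$. So (2) fails. ∎

*Proof of Theorem 1.3.* Suppose the lower limit is zero. Then there are $X_k\to X\in K$ and $L_k\to\infty$ such that $X_k$ has a decomposition of type $\gamma$ with length vector $L_k\mathbf u+o(1)$. Lemma 6.1 with $\sigma=0$ gives $X\in\mathcal R_g$, a contradiction.

In particular, $\mathbb T_\gamma(L\mathbf u)$ misses $K$ for all large $L$. So every limiting measure is supported on $\mathcal R_g$, which has zero volume by Lemma 6.2. ∎
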